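\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\F}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title[Quotients by reflection groups]{Quotients by reflection groups\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Shephard, Todd, and Chevalley, a finite complex linear group is
generated by reflections exactly when its invariants form a polynomial ring. In
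positive characteristic, the invariants of a reflection group often do not. We show
that over any field, a finite linear group is generated by reflections if and only if
its ring of invariants is that of a graded unipotent group acting on a graded
polynomial ring. It follows that the invariant field of every finite reflection group
is purely transcendental. Kemper and Malle proved this for irreducible groups by means
of their classification. We also extend Steinberg's fixed point theorem and the
eigenspace theory of Springer and Lehrer, up to powers of $p$, to all finite
reflection groups in characteristic~$p$.
\end{abstract}

\maketitle

\section{Introduction}

Two of the oldest problems in invariant theory ask when the invariants of a finite
group are as simple as they can be. Let $V$ be a vector space of dimension $n$ over a
field $\F$, and let $G\leq\Gl(V)$ be finite. The first problem is to decide whether
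$\F[V]^G$ is a polynomial ring. The second, Noether's problem, is to decide whether
the field $\F(V)^G$ is {\bf rational}, that is, purely transcendental over $\F$.
An element $s\in\Gl(V)$ is a {\bf reflection} if $s-1$ has rank one, and the
hyperplane it fixes is its {\bf mirror}. Transvections are allowed. We write $G^\circ$
for the subgroup generated by the reflections in $G$, and call $G$ a
{\bf reflection group} if $G=G^\circ$. When $|G|$ is invertible in $\F$, the reflection
groups are exactly the groups with polynomial invariants
\cite{ST,chevalley,serre}. In this article, we describe the rings of invariants of
reflection groups when this hypothesis is dropped.

A {\bf graded polynomial ring} is a polynomial ring over $\F$ in finitely many
variables of positive degrees. A {\bf graded unipotent group} is an affine algebraic
group $U$ such that $\F[U]$ is a graded polynomial ring and comultiplication preserves
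total degree. A {\bf graded action} of $U$ on a graded polynomial ring $P$ is given by
a coaction $\mu:P\to P\otimes\F[U]$ which preserves total degree. Its ring of
invariants is $P^U=\{a\in P:\mu(a)=a\otimes1\}$. Such an action is triangular: it
changes each variable by a polynomial in variables of smaller degree. The basic
example is the additive group acting on the elementary symmetric functions by
translating the roots of a polynomial.

In Section~\ref{words}, we adjoin to $\F[V]$ a variable for each short word in the
reflections of $G$ and let the reflections act on the larger ring. We show that
their invariants of low degree generate a polynomial ring.

Our main result (Theorem~\ref{main}) is that, over any field, $G$ is a reflection
group if and only if
$$
\F[V]^G\ \cong\ P^U
$$
for some graded action of a graded unipotent group $U$ on a graded polynomial ring
$P$. We deduce that {\em the invariant field of every finite reflection group is
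rational} (Theorem~\ref{rational}). In characteristic $p$, it is enough that
$G/G^\circ$ be a $p$-group. No classification is used.

Serre~\cite{serre} proved that a group with polynomial invariants is a reflection
group in every characteristic, and that the converse fails. Much work has since gone
into deciding which reflection groups have polynomial invariants. Kemper and
Malle~\cite{KM97} settled the irreducible case, and their criterion in terms of
pointwise stabilizers was extended to reducible groups by Braun~\cite{braun} (for
determinant one) and by Chen~\cite{chen}. These results give no description of the
invariants of the remaining reflection groups. For invariant fields, the closest
earlier result is again due to Kemper and Malle~\cite{KM99}, who went through the
classification of irreducible reflection groups and found that all have rational
invariant fields. A modular reflection group need not be a product of irreducible
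ones, and to our knowledge the general case has remained open.
Theorem~\ref{rational} also contains the rationality theorem of
Kuniyoshi~\cite{kuniyoshi} and Gasch\"utz~\cite{gaschuetz} for $p$-groups in
characteristic~$p$.

Our construction rests on Demazure's operators~\cite{demazure} and on the theorem of
Kac and Peterson~\cite{KP} that the ideal of generalized invariants is a complete
intersection. The new step is the introduction of the extra variables, which turn
generalized invariants into true ones. (The way the reflections act on these
variables is a variant of the Magnus embedding of a free group.) The passage from a
triangular action to a rational field is Miyata's~\cite{miyata}. The converse half of
the main theorem uses purity of the branch locus in the manner of
\cite{serre} and~\cite{KW}.

Hartmann and Shepler~\cite{HS} extended Steinberg's factorization of the
Jacobian~\cite{steinberg60} to groups with polynomial invariants over any field, and
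they point to transvections as the obstacle to a theory parallel to that of complex
reflection groups. Theorem~\ref{main} recovers a large part of that theory for all
reflection groups in characteristic $p$. We give a Jacobian formula for generators of
the invariant field (Corollary~\ref{jacobian}). We show that the pointwise stabilizer
of a subspace is an extension of a $p$-group by a reflection group
(Theorem~\ref{steinberg}). This is a modular form of Steinberg's fixed point
theorem~\cite{steinberg64}; for Weyl groups, compare~\cite{steinberg75}. Finally, we
prove that the maximal eigenspaces for a given root of unity are conjugate, and that
their normalizers act on them as reflection groups (Theorem~\ref{springer}). Over the
complex numbers, these are theorems of Springer~\cite{springer} and of Lehrer and
Springer~\cite{LS}. Reiner, Stanton, and Webb~\cite{RSW} developed Springer's theory
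of regular elements over arbitrary fields for groups with polynomial invariants; see
also~\cite{BRSW}.

\section{Adjoining variables}\label{words}

In this section, $G$ is a reflection group, $\Sigma$ is the set of its reflections,
and $S=\F[V]$. For $s\in\Sigma$, choose a linear form $l_s$ which defines the mirror
of $s$. Then $s$ acts trivially on $S/l_sS$. For a graded algebra $C$, we write $C_+$
for the ideal spanned by the homogeneous elements of positive degree.

Fix an integer $e\geq1$. For each word $w$ in the alphabet $\Sigma$ of length
$1\leq|w|\leq e$, introduce a variable $y_w$ of degree $|w|$. Put $y_\emptyset=1$ and
$$
A\ =\ S[\,y_w: 1\leq|w|\leq e\,].
$$
Words are formal, so no relations of $G$ are imposed on them. Extend each
$s\in\Sigma$ to a graded automorphism $\tilde s$ of $A$ by
$$
\tilde s(y_w)=
\begin{cases}
y_w+l_s\,y_{w'}&\text{if } w=sw',\\
y_w&\text{if $w$ does not begin with $s$.}
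\end{cases}
$$
This automorphism acts trivially on $A/l_sA$. Hence $\Delta_s=(\tilde s-1)/l_s$ is an
operator on $A$ of degree $-1$. It restricts to the usual Demazure operator on $S$,
and
\begin{equation}\label{leibniz}\tag{$\ast$}
\Delta_s(ab)\ =\ \Delta_s(a)\,b+\tilde s(a)\,\Delta_s(b).
\end{equation}
Let $B=\bigcap_s\ker\Delta_s$ be the graded subalgebra of $A$ fixed by all $\tilde s$.
Each $\Delta_s$ is $B$-linear, and $B\cap S=S^G$.

Let $C$ be either $S$ or $A$. Call an ideal of $C$ {\bf stable} if every $\Delta_s$
maps it into itself. By~(\ref{leibniz}), this can be checked on generators. Let $I_C$
be the largest stable homogeneous ideal contained in $C_+$. The ideal $I_S$ is the
ideal of {\bf generalized invariants} of $G$. For $C=S$, the next lemma is due to Kac
and Peterson~\cite{KP}. We include a proof because we need it for the nonlinear
action on $A$.

\begin{lemma}\label{kp}
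Every minimal homogeneous generating set of $I_C$ is a regular sequence in $C$.
\end{lemma}
\begin{proof}
Let $g_1,\ldots,g_r$ be such a set, listed in order of increasing degree. Let $\fa$
be the ideal generated by the coefficients of all relations $\sum_i a_ig_i=0$. It is
homogeneous, and $\fa\subseteq C_+$ by minimality. We claim that $\fa$ is stable.

Fix $s$. Since $\Delta_s$ lowers degrees, we may write
$\Delta_s(g_i)=\sum_{j<i}c_{ij}g_j$. Applying $\Delta_s$ to a relation
$\sum_i a_ig_i=0$ gives a new relation, in which the coefficient of $g_j$ is
$$
\Delta_s(a_j)+\sum_{i>j}c_{ij}\bigl(a_i+l_s\Delta_s(a_i)\bigr).
$$
This element and all the $a_i$ lie in $\fa$. Descending induction on $j$ gives
$\Delta_s(a_j)\in\fa$, which proves the claim.

Hence $\fa\subseteq I_C$, and so $I_C/I_C^2$ is a free $C/I_C$-module with basis
$g_1,\ldots,g_r$. By the theorem of Ferrand and Vasconcelos \cite[Thm.~2.2.8]{BH}, a
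proper ideal $I$ of finite projective dimension in a Noetherian local ring is
generated by a regular sequence if $I/I^2$ is free over the quotient ring. Localizing
at $C_+$, we find that $I_C$ has height $r$. The lemma follows since $C$ is
Cohen--Macaulay.
\end{proof}

The new variables are dual to the words in the operators $\Delta_s$. This yields an
analogue of Taylor's formula.

\begin{lemma}\label{taylor}
Every homogeneous $a\in A$ of degree $m\leq e$ has a unique expansion
$$
a=\sum_{|w|\leq m}b_w\,y_w,\qquad b_w\in B\ \text{ homogeneous of degree } m-|w|.
$$
If $a$ lies in a stable ideal, then so does every $b_w$.
\end{lemma}
\begin{proof}
For $w=s_1\cdots s_r$, put $\Delta_w=\Delta_{s_r}\cdots\Delta_{s_1}$. Then
$\Delta_w(y_{ww'})=y_{w'}$, and $\Delta_w(y_{w''})=0$ if $w''$ does not begin with
$w$. In particular, if $w$ is a longest word with $b_w\neq0$, then
$\Delta_w(\sum b_{w'}y_{w'})=b_w$. This proves uniqueness.

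Suppose $a\neq0$, and let $r\leq m$ be the greatest length of a word $w$ with
$\Delta_w(a)\neq0$. For $|w|=r$, the element $b_w=\Delta_w(a)$ lies in $B$ by the
choice of $r$. The difference $a-\sum_{|w|=r}b_wy_w$ is killed by $\Delta_w$ for all
$w$ of length $r$. This difference and the $b_w$ lie in every stable ideal containing
$a$. The remaining assertions follow by induction on $r$.
\end{proof}

Let $P$ be the subalgebra of $B$ generated by its homogeneous elements of degree at
most $e$.

\begin{prop}\label{poly}
The algebra $P$ is a graded polynomial ring, and $A$ is a free $P$-module.
\end{prop}
\begin{proof}
The ideal $P_+A$ is stable, so $P_+A\subseteq I_A$. By Lemma~\ref{taylor}, the two
ideals agree in degrees at most $e$.

Let $z_1,\ldots,z_M$ be minimal homogeneous generators of the algebra $P$. They have
degree at most $e$. We claim that they are linearly independent modulo $A_+I_A$.
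Suppose a homogeneous linear combination $z$ of the $z_i$ lies in $A_+I_A$. By the
previous paragraph, $z=\sum_j a_jb_j$ with $a_j\in A_+$ and $b_j\in P_+$ homogeneous
and $\deg a_j+\deg b_j=\deg z$. Expand $a_j=\sum_w b_{j,w}\,y_w$ as in
Lemma~\ref{taylor}. Since $z\in B$, comparing coefficients of $y_\emptyset$ gives
$$
z\ =\ \sum_j b_{j,\emptyset}\,b_j\ \in\ P_+^2 .
$$
The $z_i$ are linearly independent modulo $P_+^2$, so the combination is trivial.

Thus $z_1,\ldots,z_M$ are part of a minimal homogeneous generating set of $I_A$. By
Lemma~\ref{kp}, they form a regular sequence in $A$. A homogeneous regular sequence in
a graded polynomial ring is algebraically independent, and the ring is free over the
subalgebra it generates.
\end{proof}

It remains to remove the new variables. Consider the free associative algebra on
symbols $t_s$ ($s\in\Sigma$) modulo the monomials $t_w$ of length greater than $e$.
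Let $U$ be its group of units with constant term $1$. Taking $y_w$ to be the
coefficient of $t_w$, we identify $\F[U]$ with $\F[y_w:1\leq|w|\leq e]$ and $A$ with
$\F[V\times U]$. The group $U$ acts on $V\times U$ by right multiplication on the
second factor. The corresponding coaction $\mu:A\to A\otimes\F[U]$ is
$$
\mu(f)=f\otimes1\quad(f\in S),\qquad
\mu(y_w)=\sum_{w=w'w''}y_{w'}\otimes y_{w''}.
$$
Thus $U$ is a graded unipotent group, the action is graded, and $A^U=S$.

\begin{prop}\label{model}
The action of $U$ restricts to a graded action on $P$. If $S^G$ is generated in
degrees at most $e$, then $P^U=S^G$.
\end{prop}
\begin{proof}
The automorphism $\tilde s$ is the pullback of functions along the map
\begin{equation}\label{left}\tag{$\ast\ast$}
(v,u)\ \longmapsto\ \bigl(s^{-1}v,\ (1+l_s(v)\,t_s)\,u\bigr).
\end{equation}
Left and right multiplication commute, so $(\tilde s\otimes1)\mu=\mu\tilde s$ and
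$\mu(B)\subseteq B\otimes\F[U]$. As $\mu$ preserves total degree,
$\mu(P)\subseteq P\otimes\F[U]$. Finally, $P^U=P\cap S\subseteq B\cap S=S^G$, with
equality as soon as $P$ contains generators of $S^G$.
\end{proof}

\section{The quotient is unipotent}

In this section, we show that the conclusion of Proposition~\ref{model}
characterizes reflection groups. The two lemmas will be used again in
Section~\ref{geometry}.

We say that a morphism of integral Noetherian schemes {\bf contracts no divisor} if
the preimage of each closed subset of codimension at least two has codimension at
least two. Flat morphisms have this property. So do dominant morphisms of varieties
whose nonempty fibers all have the same dimension. The property is preserved by
composition.

\begin{lemma}\label{purity}
Assume that $\F$ is algebraically closed, and let $K\leq\Gl(E)$ be a finite linear
group. Let $T$ be a complete regular local $\F$-algebra with residue field $\F$. Then
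every morphism $\Spec T\to E/K$ which contracts no divisor lifts to $E/K^\circ$.
\end{lemma}
\begin{proof}
Remove from $E$ the fixed spaces of codimension at least two of elements of $K$. The
stabilizer of any remaining vector lies in $K^\circ$. Hence $E/K^\circ\to E/K$ is
finite and \'etale outside a closed subset of codimension at least two. It pulls back
to a finite \'etale cover of an open set $\Omega\subseteq\Spec T$ whose complement has
codimension at least two. By the Zariski--Nagata purity theorem
\cite[X, Cor.~3.3]{SGA1}, this cover extends to a finite \'etale cover of the regular
scheme $\Spec T$. That cover is trivial, because $T$ is complete with algebraically
closed residue field. We obtain a lift $\Omega\to E/K^\circ$. It extends to $\Spec T$
since $E/K^\circ$ is affine and $T$ is normal.
\end{proof}

\begin{lemma}\label{converse}
Assume that $\F$ is algebraically closed, and let $K\leq\Gl(E)$ be a finite linear
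group. Let $P$ be a graded polynomial ring and $\chi:\Spec P\to E/K$ a dominant
morphism such that $\chi^*$ multiplies degrees by a fixed integer $r\geq1$. If $\chi$
contracts no divisor and its general fiber is irreducible, then $K$ is a reflection
group.
\end{lemma}
\begin{proof}
Let $T$ be the completion of $P$ at $P_+$. By Lemma~\ref{purity}, $\chi^*$ extends to
a homomorphism $\alpha:\F[E]^{K^\circ}\to T$. Let $f\in\F[E]^{K^\circ}$ be homogeneous
of degree $m$. Then $\alpha(f)$ is a root of a polynomial
$X^k+a_1X^{k-1}+\cdots+a_k$ with $a_i\in P$ homogeneous of degree $rmi$. For
$\lambda\in\F^*$, multiplying the component of $\alpha(f)$ of each degree $j$ by
$\lambda^{j-rm}$ produces another root. There are only finitely many roots in the
domain $T$, so $\alpha(f)$ is homogeneous of degree $rm$ and lies in $P$.

Thus $\chi$ factors through a morphism $\Spec P\to E/K^\circ$, which is dominant for
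reasons of dimension. A general fiber of $E/K^\circ\to E/K$ consists of $[K:K^\circ]$
points, all in the image of this morphism. A general fiber of $\chi$ therefore has at
least $[K:K^\circ]$ connected components, and $K=K^\circ$.
\end{proof}

A subring $R$ of a domain $P$ is {\bf factorially closed} if every divisor in $P$ of
a nonzero element of $R$ lies in $R$.

\begin{theorem}\label{main}
Let $\F$ be any field, and let $G\leq\Gl(V)$ be a finite group. The following are
equivalent:
\begin{enumerate}
\item $G$ is generated by reflections.
\item There is a graded action of a graded unipotent group $U$ on a graded polynomial
ring $P$ such that $\F[V]^G\cong P^U$ as graded algebras.
\item $\F[V]^G$ is isomorphic, as a graded algebra, to a factorially closed graded
subalgebra of a graded polynomial ring.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $\F[V]^G$ is finitely generated, (1) implies (2) by Propositions~\ref{poly}
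and~\ref{model}.

Assume (2), and let $ab$ be a nonzero element of $P^U$. Then $\mu(a)\mu(b)$ has degree
zero in the variables of $\F[U]$, and hence so do $\mu(a)$ and $\mu(b)$. Evaluating at
the identity of $U$ shows that $a$ and $b$ are invariant. This gives~(3).

Assume (3), and regard $R=\F[V]^G$ as a subring of the polynomial ring $P$. Let
$\chi:\Spec P\to V/G$ be the corresponding morphism. If a height one prime $fP$
contains a nonzero element $a$ of $R$, then $f$ and $a/f$ lie in $R$. Hence
$fP\cap R=fR$ has height one, and $\chi$ contracts no divisor.

Next, suppose $x\in\Quot(P)$ is nonzero and algebraic over $\Quot(R)$. For some
nonzero $a\in R$, the element $ax$ is integral over $R$ and thus lies in $P$. It
divides the nonzero constant term of an integral equation of least degree, so
$ax\in R$. Hence $\Quot(R)$ is algebraically closed in $\Quot(P)$. It follows that the
fibers of $\chi$ over a dense open set are geometrically irreducible
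\cite[4.5.9 and 9.7.7]{EGA}.

Both properties of $\chi$ persist over an algebraic closure of $\F$, and
Lemma~\ref{converse} gives~(1).
\end{proof}

\section{The invariant field}

In this section, the field $\F$ is again arbitrary. We use the following form of
Miyata's argument~\cite{miyata}.

\begin{lemma}\label{miyata}
Let $P=\F[z_1,\ldots,z_M]$ be a graded polynomial ring, and put
$P^{(j)}=\F[z_1,\ldots,z_j]$. Let $D$ be a polynomial ring over $\F$. Consider a
family of algebra homomorphisms $\tau:P\to P\otimes D$ satisfying
$$
\tau(z_j)\in z_j+P^{(j-1)}\otimes D\qquad\text{for all } j.
$$
Assume that the algebra $R$ of elements fixed by all $\tau$ is graded. Then
$\Quot(R)$ is generated over $\F$ by algebraically independent homogeneous elements
of $R$.
\end{lemma}
\begin{proof}
Put $R^{(j)}=R\cap P^{(j)}$, and suppose that $R^{(j)}\neq R^{(j-1)}$. Let
$f\in R^{(j)}$ have least positive degree in $z_j$. Passing to a homogeneous
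component, we may assume that $f$ is homogeneous. Let $c$ be its leading coefficient
as a polynomial in $z_j$. Comparing leading coefficients in $\tau(f)=f$ shows that
$c\in R^{(j-1)}$.

For $h\in R^{(j)}$, divide with remainder in $P^{(j-1)}[z_j]$ to get
$$
c^kh=h'f+h'',\qquad \deg_{z_j}h''<\deg_{z_j}f .
$$
Applying $\tau$ gives $(\tau(h')-h')f=h''-\tau(h'')$. The right side has smaller
degree in $z_j$ than $f$, so both sides vanish. Thus $h'$ and $h''$ lie in $R^{(j)}$,
and $h''\in R^{(j-1)}$ by the choice of $f$. Induction on $\deg_{z_j}h$ gives
$h\in R^{(j-1)}[c^{-1},f]$.

Hence $\Quot(R^{(j)})=\Quot(R^{(j-1)})(f)$, and $f$ is transcendental over
$P^{(j-1)}$. The lemma follows by induction on $j$.
\end{proof}

\begin{theorem}\label{rational}
Let $\F$ be any field, and let $G\leq\Gl(V)$ be a finite reflection group. Then there
are homogeneous invariants $f_1,\ldots,f_n\in\F[V]^G$ with
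$$
\F(V)^G\ =\ \F(f_1,\ldots,f_n).
$$
In particular, $\F(V)^G$ is rational. If $\F$ has characteristic $p>0$, the same holds
for every finite group $G$ such that $G/G^\circ$ is a $p$-group.
\end{theorem}
\begin{proof}
Apply Section~\ref{words} to $G^\circ$, with $e$ so large that $P^U=S^{G^\circ}$. List
the variables $z_j$ of $P$ in order of increasing degree. Since the action is graded,
$\mu(z_j)\in z_j+P^{(j-1)}\otimes\F[U]$. If $G=G^\circ$, the theorem now follows from
Lemma~\ref{miyata}. The number of generators is $n$, the transcendence degree of
$\F(V)^G=\Quot(S^G)$.

In general, $G=G^\circ Q$ for a Sylow $p$-subgroup $Q$. For $g\in Q$ and $s\in\Sigma$,
write $s'=gsg^{-1}$ and $g(l_s)=\kappa_g(s)\,l_{s'}$ with $\kappa_g(s)\in\F^*$. Extend
the action of $Q$ from $S$ to $A$ by
$$
g(y_{s_1\cdots s_r})=\kappa_g(s_1)\cdots\kappa_g(s_r)\ y_{s_1'\cdots s_r'}.
$$
This is a tensor power of the monomial representation of $Q$ on $\bigoplus_s\F\,l_s$.
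One checks on generators that $g\,\tilde s=\widetilde{s'}\,g$. Hence $Q$ preserves $B$
and $P$. A $p$-group acts by unitriangular matrices, in a suitable basis, on each
graded piece of $P_+/P_+^2$. We may therefore choose the $z_j$ so that, in addition,
$g(z_j)\in z_j+P^{(j-1)}$ for all $g\in Q$. Now apply Lemma~\ref{miyata} to the family
consisting of $\mu$ and the elements of $Q$. Its fixed algebra is
$(S^{G^\circ})^Q=S^G$.
\end{proof}

For a mirror $H$ of $G$, let $l_H$ be a defining linear form and $G_H$ the pointwise
stabilizer. Hartmann and Shepler~\cite{HS} show that $S^{G_H}$ is a polynomial ring
$\F[f_1^H,\ldots,f_n^H]$ with homogeneous generators, and that the Jacobian
determinant of the $f_j^H$ is a nonzero scalar multiple of $l_H^{m_H}$, where
$m_H=\sum_j(\deg f^H_j-1)$. Their factorization of the Jacobian of basic invariants
is the case $c\in\F^*$ of the following.

\begin{cor}\label{jacobian}
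Let $G$ be a reflection group, and let $f_1,\ldots,f_n$ be as in
Theorem~\ref{rational}. Their Jacobian determinant is
$$
J\ =\ c\ \prod_H l_H^{m_H}
$$
for a nonzero invariant $c$, where $H$ runs over the mirrors of $G$. The birational
morphism $F=(f_1,\ldots,f_n):V/G\to\mathbb A^n$ is a local isomorphism exactly where
$c$ does not vanish.
\end{cor}
\begin{proof}
We may assume that $\F$ is algebraically closed. We have $J\neq0$ because $\F(V)$ is
separable over $\F(f_1,\ldots,f_n)$. By the chain rule, $J$ is a scalar multiple of
$l_H^{m_H}J_H$, where $J_H=\det(\partial f_i/\partial f_j^H)\in S^{G_H}$. Hence $c$ is
a polynomial, and $J_H$ is a scalar multiple of
$c\prod_{H'\neq H}l_{H'}^{m_{H'}}$. The group $G_H$ multiplies the last product by
scalars. These scalars equal $1$ since the product does not vanish identically on $H$.
Thus $c$ is invariant under each $G_H$, and so under $G$.

Outside a closed set of codimension at least two, a vector $v$ either has trivial
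stabilizer, or lies on a single mirror $H$ and has stabilizer $G_H$. The map
$V/G_v\to V/G$ is \'etale at the image of $v$ \cite[V, Prop.~2.2]{SGA1}. So for such
$v$, the morphism $F$ is \'etale at the image of $v$ if and only if $c(v)\neq0$. A
birational morphism to a smooth variety is \'etale exactly where it is a local
isomorphism, and the locus where it is not has pure codimension one
\cite[21.12.12]{EGA}. This locus and the zero set of $c$ agree outside codimension
two. Hence they are equal.
\end{proof}

\section{Stabilizers and eigenspaces}\label{geometry}

In this section, $\F$ is algebraically closed of characteristic $p>0$, and $G$ is a
reflection group. We keep the notation of Section~\ref{words}, write $I=I_S$, and take
$e$ so large that both the algebra $S^G$ and the ideal $I$ are generated in degrees at
most $e$. With $Y=\Spec P$, the inclusions $S^G\subseteq P\subseteq A$ give morphisms
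$$
V\times U\ \stackrel{\phi}{\longrightarrow}\ Y\
\stackrel{\psi}{\longrightarrow}\ V/G .
$$
The map $\phi$ is faithfully flat by Proposition~\ref{poly}, and it commutes with the
right action of $U$. The gradings define actions of $\F^*$ on all these varieties, and
$\phi$ and $\psi$ commute with them. The group $U$ is nilpotent of $p$-power exponent,
so its finitely generated subgroups are finite $p$-groups.

Let $\tilde G$ be the group of automorphisms of $V\times U$ generated by the
maps~(\ref{left}). The morphism $\phi$ is constant on its orbits. Every element of
$\tilde G$ has the form $(v,u)\mapsto(gv,\,c(v)u)$ for some $g\in G$ and some morphism
$c:V\to U$. This defines a surjection $\tilde G\to G$.

\begin{lemma}\label{lift}
Let $v\in V$.
\begin{enumerate}
\item Every $g\in G_v$ of order prime to $p$ lifts to an element of $\tilde G$ which
fixes $(v,1)$.
\item The fiber of $\psi$ over the image of $v$ is the $U$-orbit of $\phi(v,1)$.
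\end{enumerate}
\end{lemma}
\begin{proof}
Elements in the kernel of $\tilde G\to G$ have $p$-power order. So any lift of $g$ has
finite order, and a suitable power of it is a lift $\gamma$ of order prime to $p$. On
$\{v\}\times U$, the map $\gamma$ is left multiplication by an element of $U$. That
element has both $p$-power order and order prime to $p$, so it is trivial. This
proves~(1).

Since $\phi$ is surjective, the fiber in (2) is $\phi(Gv\times U)$. This set equals
$\phi(\{v\}\times U)$ because $\phi$ is $\tilde G$-invariant.
\end{proof}

\begin{theorem}\label{steinberg}
Let $G_X$ be the pointwise stabilizer in $G$ of a subspace $X\subseteq V$. Then
$G_X/G_X^\circ$ is a $p$-group. Equivalently, every element of $G$ of order prime to
$p$ is a product of reflections in $G$ whose mirrors contain its fixed space.
\end{theorem}
\begin{proof}
Choose $v\in X$ with $G_v=G_X$, and call this group $K$. Let $g\in K$ have order prime
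to $p$. We must show that $g\in K^\circ$. By Lemma~\ref{lift}, $g$ lifts to an element
$\gamma\in\tilde G$ fixing $x=(v,1)$.

Let $\hat A$ and $T$ be the completed local rings of $V\times U$ at $x$ and of $Y$ at
$\phi(x)$. Both are regular, and $T\to\hat A$ is faithfully flat. We regard $T$ and
$S$ as subrings of $\hat A$. The element $\gamma$ acts on $\hat A$ and fixes $T$
pointwise.

Since $V/K\to V/G$ is \'etale at the image of $v$, the completion of $S^G$ at the
image of $v$ contains $S^K$. As $S^G\subseteq P$, it follows that $S^K\subseteq T$. The
composite
$$
\Spec\hat A\longrightarrow\Spec T\longrightarrow V/K
$$
contracts no divisor, because $\hat A$ is flat over $S$. The first map is faithfully
flat, so the second also contracts no divisor. By Lemma~\ref{purity}, the inclusion
$S^K\subseteq T$ extends to a homomorphism $S^{K^\circ}\to T$. Since
$\F(V)^{K^\circ}$ is Galois over $\F(V)^K$, any two $S^K$-algebra homomorphisms from
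$S^{K^\circ}$ to the domain $\hat A$ have the same image. Hence
$S^{K^\circ}\subseteq T$. So $g$ fixes $S^{K^\circ}$ pointwise, and $g\in K^\circ$.
\end{proof}

The statement of Theorem~\ref{steinberg} is unaffected by extending the ground field.
Combining it with Theorem~\ref{rational}, we obtain:

\begin{cor}
Let $G\leq\Gl(V)$ be a finite reflection group over any field of characteristic $p$.
The stabilizer of a vector which lies on no mirror is a $p$-group. The pointwise
stabilizer of any subspace has a rational invariant field.
\end{cor}

We turn to eigenspaces. The ideal $I$ contains $S^G_+$, so it has height $n$. By
Lemma~\ref{kp}, it is generated by a homogeneous regular sequence $g_1,\ldots,g_n$. We
call the degrees $d_1\leq\cdots\leq d_n$ of these generators the {\bf generalized
degrees} of $G$. They were introduced in~\cite{KP}. The next lemma is elementary, and
we make no claim to its novelty.

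\begin{lemma}\label{degrees}
Let $q$ be the largest power of $p$ dividing $|G|$.
\begin{enumerate}
\item There are homogeneous invariants $h_1,\ldots,h_n$ of degrees
$qd_1,\ldots,qd_n$ whose only common zero is the origin.
\item $|G|=p^k\,d_1\cdots d_n$ for some $k\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $\Delta_s(g_i)$ lies in $(g_1,\ldots,g_{i-1})$. Hence $G$ preserves this ideal
and fixes $g_i$ modulo it. Let $h_i$ be the $q$-th elementary symmetric function of
the $|G|$ translates of $g_i$. Then $h_i\equiv\binom{|G|}{q}g_i^q$ modulo
$(g_1,\ldots,g_{i-1})$, and the binomial coefficient is prime to $p$. This proves~(1).
It also shows that $|G|$ divides $[\F(V):\F(h_1,\ldots,h_n)]=q^nd_1\cdots d_n$.

It remains to show that $d_1\cdots d_n=\dim S/I$ divides $|G|$. Let
$\fa\subsetneq\fb$ be stable homogeneous ideals of $S$ with no such ideal strictly
between them. Choose a homogeneous $f\in\fb\setminus\fa$ of least degree. Then
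$\Delta_s(af)\equiv\Delta_s(a)f$ modulo $\fa$ for all $a\in S$, so the ideals
$\fa+Sf$, $\fa+If$, and $(\fa:f)$ are stable. It follows that $\fb=\fa+Sf$ and
$(\fa:f)=I$, whence $\fb/\fa\cong S/I$. Thus $\dim S/I$ divides the codimension of
every stable homogeneous ideal of finite codimension.

Now take a vector $v$ with trivial stabilizer. No $l_s$ vanishes at a point of $Gv$,
so the ideal of $Gv$ is stable. The top degree forms of its elements span a stable
homogeneous ideal of codimension $|G|$.
\end{proof}

\begin{lemma}\label{zerofiber}
The variables of $P$ can be chosen so that the ideal of $\psi^{-1}(0)$ is generated by
$n$ of them, of degrees $d_1,\ldots,d_n$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lift}, the closed set $\psi^{-1}(0)$ is the orbit
$\phi(\{0\}\times U)$. It is therefore smooth, and its ideal is $\fp=P\cap S_+A$. We
claim that $\fp A=IA$.

The ideal $\fp A$ of $S\otimes\F[U]$ is preserved by $U$, so it is generated by
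$\fp A\cap S$. This intersection is a stable homogeneous ideal in $S_+$. Hence
$\fp A\subseteq IA$. Conversely, $IA$ is a stable ideal of $A$. By Lemma~\ref{taylor},
each $g_i$ is a combination of the $y_w$ with coefficients in
$P\cap IA\subseteq\fp$. This proves the claim.

Since $A$ is flat over both $P$ and $S$, there are graded isomorphisms
$$
\fp\otimes_P\F\ \cong\ \fp A\otimes_A\F\ \cong\ I\otimes_S\F .
$$
So $\fp$ is minimally generated by $n$ homogeneous elements of degrees
$d_1,\ldots,d_n$. They are linearly independent modulo $P_+^2$ because $P/\fp$ is
regular. Hence they are part of a system of variables for $P$.
\end{proof}

For $g\in G$ and $\zeta\in\F^*$, let $V(g,\zeta)$ be the $\zeta$-eigenspace of $g$.
Let $a(d)$ be the number of generalized degrees of $G$ divisible by $d$.

\begin{theorem}\label{springer}
Let $\zeta\in\F^*$ have finite order $d$, and let $E$ be maximal under inclusion among
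the subspaces $V(g,\zeta)$. Let $N\leq\Gl(E)$ be the group induced on $E$ by its
setwise stabilizer in $G$.
\begin{enumerate}
\item The space $E$ has dimension $a(d)$, and every other maximal $\zeta$-eigenspace
is conjugate to $E$ under $G$.
\item The group $N$ is a reflection group. Two vectors of $E$ are conjugate under $G$
if and only if they are conjugate under $N$.
\item Up to reordering and powers of $p$, the generalized degrees of $N$ are those
generalized degrees of $G$ which are divisible by $d$.
\end{enumerate}
\end{theorem}
\begin{proof}
Note that $d$ is prime to $p$. A superscript $\zeta$ will denote the variety of points
fixed by $\zeta\in\F^*$. Both $Y^\zeta$ and $U^\zeta$ are coordinate subspaces. The set
$Z=(V/G)^\zeta$ is the union of the images of the $V(g,\zeta)$.

We first show that $\psi^\zeta:Y^\zeta\to Z$ is surjective with irreducible fibers. We
use Glauberman's lemma \cite[Lemma~3.24]{isaacs}. It states that if a finite $p$-group
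acts transitively on a set, and a group of order prime to $p$ acts compatibly on both,
then the latter has a fixed point in the set, and its fixed subgroup is transitive on
its fixed points. Let $O$ be the fiber of $\psi$ over a point of $Z$. It is a $U$-orbit
preserved by $\zeta$. Take $y\in O$ and write $\zeta y=yu$. The elements $\zeta^iu$
generate a finite $p$-group $U_0$, and $\zeta$ preserves both $U_0$ and $yU_0$. So $O$
contains a point fixed by $\zeta$. If $y$ and $yu$ are two such points, the same
construction shows that $yu\in yU^\zeta$. Thus $O^\zeta$ is a single orbit of the
irreducible group $U^\zeta$, as required.

In particular, $Z$ is irreducible, so it is the image of a single eigenspace. Every
$V(g,\zeta)$ lies in the union of the $G$-translates of that eigenspace, and hence in
one of them. So the maximal eigenspaces are conjugate, and $Z$ is the image of $E$.
The invariants $h_i$ of Lemma~\ref{degrees} with $d\nmid d_i$ vanish on $E$. The other
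$a(d)$ have no common zero in $E\setminus\{0\}$, so $\dim E\leq a(d)$. By
Lemma~\ref{zerofiber}, the fiber of $\psi^\zeta$ over $0$ has codimension $a(d)$ in
$Y^\zeta$. Hence $\dim E=\dim Z\geq a(d)$, and (1) follows.

Moreover, every fiber of $\psi^\zeta$ has codimension $a(d)$. Indeed, the union of the
fibers of smaller codimension is closed and preserved by $\F^*$. If it were nonempty,
it would contain the origin.

Now consider the finite surjection $\nu:E/N\to Z$. Suppose $v\in E$ lies in none of
the proper subspaces $E\cap g^{-1}E$ with $gE\neq E$. Then $Gv\cap E=Nv$. So $\nu$ is
generically injective, and $\F(E)^N$ is purely inseparable over $\F(Z)$. Choose a
power $r$ of $p$ with $f^r\in\F(Z)$ for all $f\in\F[E]^N$. These elements $f^r$ are
integral over $\F[Z]$, so they lie in the normal ring $\F[Y^\zeta]$. Thus $\F[E]^N$
embeds in
$$
P'=\F[Y^\zeta]^{1/r}.
$$
This is a polynomial ring in the $r$-th roots of the variables of $\F[Y^\zeta]$. Give
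each root the degree of the corresponding variable. We obtain a dominant morphism
$\chi:\Spec P'\to E/N$ such that $\chi^*$ multiplies degrees by $r$. The composite
$\nu\chi$ is $\psi^\zeta$ preceded by the homeomorphism $\Spec P'\to Y^\zeta$.

Each fiber of $\nu\chi$ is irreducible, and $\nu$ is finite, so $\chi$ is constant on
that fiber. Hence the nonempty fibers of $\chi$ are exactly the fibers of $\nu\chi$.
They are irreducible and all of the same dimension. By Lemma~\ref{converse}, $N$ is a
reflection group.

An equidimensional dominant morphism to a normal variety is open \cite[14.4.4]{EGA}.
So the image of $\chi$ is open. It is preserved by $\F^*$ and contains the origin, and
thus is all of $E/N$. Each fiber of $\nu$ is therefore the image of a fiber of
$\nu\chi$, that is, a single point. This proves~(2).

Finally, let $\xi\in\F^*$ have finite order $m$. The bijection $\nu$ maps $(E/N)^\xi$
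onto the set of points of $V/G$ fixed by both $\zeta$ and $\xi$. We compute the
dimensions of these two sets by applying (1) to $N$ and to $G$. It follows that the
number of generalized degrees of $N$ divisible by $m$ is $a(\lcm(d,m))$. This is the
number of $d_i$ divisible by both $d$ and $m$. As $m$ runs over the integers prime to
$p$, these counts determine a list of positive integers up to reordering and powers of
$p$, which proves~(3).
\end{proof}

\section{Examples}

The first example carries out the construction of Section~\ref{words} in the smallest
case. The others show that the powers of $p$ in Section~\ref{geometry} cannot be
avoided.

\begin{example}
Assume $2\neq0$ in $\F$, and let $G=\{1,s\}$ act on $S=\F[x]$ by $s(x)=-x$. Take
$l_s=x$ and $e=2$. Then $A=\F[x,y_s,y_{ss}]$, and
$$
\tilde s(y_s)=y_s+x,\qquad \tilde s(y_{ss})=y_{ss}+xy_s .
$$
By Lemma~\ref{taylor}, $B$ has dimension $1$ in degree $1$ and dimension $2$ in degree
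$2$. Hence $P=\F[\,x+2y_s,\ x^2\,]$. The group $U$ translates the first variable and
fixes the second, so $P^U=\F[x^2]=S^G$.
\end{example}

\begin{example}
Let $\F$ have characteristic $p\geq5$, and let the symmetric group $G=S_p$ act on
$V=\F^p/\F(1,\ldots,1)$. Its reflections are the transpositions. The vector
$(0,1,\ldots,p-1)$ lies on no mirror, yet its stabilizer is cyclic of order $p$. So
the $p$-group in Theorem~\ref{steinberg} can be nontrivial. By Serre's
theorem~\cite{serre}, applied at this vector, $\F[V]^G$ is not a polynomial ring.

Here a small unipotent model is available. Let $\sigma_0=1,\sigma_1,\ldots,\sigma_p$
be the elementary symmetric functions on $\F^p$. Then $\F[V]^G$ is the ring of
invariants of the graded action of the additive group on
$\F[\sigma_1,\ldots,\sigma_p]$ given by
$$
\sigma_k\ \longmapsto\ \sum_{j=0}^k\binom{p-j}{k-j}\,\sigma_j\,t^{k-j}.
$$
This action fixes $\sigma_1$ and sends $\sigma_2$ to $\sigma_2-\sigma_1t$. Substituting
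$t=\sigma_2/\sigma_1$ and clearing denominators gives invariants
$$
f_k=\sum_{j=0}^k\binom{p-j}{k-j}\,\sigma_j\,\sigma_1^{\,j}\,\sigma_2^{\,k-j}
\qquad(3\leq k\leq p),
$$
and $\F(V)^G=\F(\sigma_1,f_3,\ldots,f_p)$.
\end{example}

\begin{example}
Let $\F$ contain the finite field $\F_q$ of characteristic $p$. Let $G\cong\F_q$ act on
$S=\F[x,z]$ by the transvections $x\mapsto x+az$, $z\mapsto z$ for $a\in\F_q$. The
ideal $(z)$ is stable, and modulo $z$ the Demazure operators are the nonzero multiples
$a\,d/dx$. Hence $I_S=(z,x^p)$, and the generalized degrees are $1$ and $p$. The basic
invariants $z$ and $x^q-xz^{q-1}$ have degrees $1$ and $q$.

This is the only kind of discrepancy that can occur. If $G$ has polynomial invariants,
then $\dim(V/G)^\zeta$ is the number of degrees of basic invariants divisible by the
order of $\zeta$. By Theorem~\ref{springer}, these degrees agree with the generalized
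degrees up to reordering and powers of $p$.
\end{example}

\end{document}
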